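# Absorbing Cantor sets in dynamical systems: homoclinic tangencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every real-analytic one-parameter family of surface diffeomorphisms which generically unfolds a dissipative homoclinic tangency contains a map with a Cantor set $K$ such that

- $K$ is minimal and has zero area;
- the basin of $K$ has positive area;
- the basin of $K$ is nowhere dense.

This also happens in the quadratic Hénon family, for every sufficiently small non-zero Jacobian. Thus, for analytic diffeomorphisms, absorbing Cantor sets occur in codimension one. Bruin, Keller, Nowicki and van Strien raised the question of codimension one for interval maps.

## 1 Introduction

An invariant set may attract many orbits in the sense of measure and few in the sense of topology. Let $K$ be a compact invariant set of a smooth map, and let $B(K)=\{z:\emptyset\neq\omega(z)\subset K\}$ be its basin. Following [BKNS], we call $K$ an *absorbing Cantor set* if it is a minimal Cantor set of zero Lebesgue measure and $B(K)$ is meagre but has positive Lebesgue measure. Such a set is a metric attractor but not a topological one [Mi].

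Bruin, Keller, Nowicki and van Strien [BKNS] proved that a $C^2$ unimodal Fibonacci map has an absorbing Cantor set if the order of its critical point is large. These maps are not invertible, and a typical one-parameter family never meets a critical point of high order. The authors asked whether absorbing Cantor sets of smooth interval maps are a codimension-one phenomenon. They also conjectured that such sets exist for diffeomorphisms in every dimension at least two. We show that for diffeomorphisms one parameter and a quadratic fold are enough.

**Main Theorem.** *Let $(\varphi_t)$ be a real-analytic one-parameter family of diffeomorphisms of a surface. Suppose that $\varphi_0$ has a dissipative periodic saddle with a quadratic homoclinic tangency which unfolds generically. Then there are parameters $t$ arbitrarily close to $0$ for which $\varphi_t$ has an absorbing Cantor set. Its basin is nowhere dense.*

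Here *dissipative* means that the product of the eigenvalues has modulus less than one. The tangency *unfolds generically* if the tip of the fold crosses the stable manifold with non-zero speed. These hypotheses persist when the family is perturbed. So the conclusion holds for every member of an open set of analytic one-parameter families.

**Theorem 1.1.** *There is $b_0>0$ such that for every $b$ with $0<|b|<b_0$ there is $a$ for which the Hénon map $(x,y)\mapsto(a-x^2-by,\,x)$ has an absorbing Cantor set.*

The conjecture of [BKNS] follows. For $b>0$, take the product of this map, restricted to a trapping rectangle, with a linear contraction. This gives an orientation preserving embedding of a ball into its interior, which extends to a smooth diffeomorphism of any manifold of that dimension.

### 1.1 Some comments on the Main Theorem and its proof

Theorem 1.1 fails for $b=0$, since unimodal maps with a quadratic critical point have no absorbing Cantor set [Ly, Sh]. The theorem of [BKNS] has been extended to other combinatorics [Br], to Fibonacci maps of order $5.1$ with computer assistance [DG], and to symmetric bimodal maps [Ji]. All these examples have degenerate critical points.

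In dimension two, the period doubling Cantor sets of [CLM] are both metric and topological attractors. They can coexist with infinitely many sinks [Ne, BMP]. The work closest to our construction is Berger's [Be]. Using two parameters, he obtains two coexisting renormalizations of a Hénon-like map from different parts of its critical region. We also use two parts of the critical region, but must make them cooperate with only one parameter. Wandering domains, which we have to exclude, were excluded for period doubling maps by Ou [Ou] with a different method.

We do not settle the question of [BKNS] for interval maps, nor do we treat families which are only $C^\infty$. Our Cantor set is Lyapunov stable. It therefore does not lie in a larger transitive set, as asked in [B+, Question 1].

The proof runs as follows.

- We construct an infinitely renormalizable map, and show that almost all the area passes from each level to the next.
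- At infinitely many levels we bring the renormalized map close to $2-x^2$. Some orbits then miss the next level, and we catch them in a separate trap.
- The parameter interval on which this trap exists might lie inside a periodic window of the renormalized map, which would stop the induction. An interpolation argument in the style of Gelfond [Ge] shows that one of the available traps avoids this.
- Finally we show that every open set contains a point which falls into a trap.

## 2 Renormalization of Hénon-like families

Fix a small $\delta>0$. A *Hénon-like family with Jacobian* $\beta\in\mathbb R\setminus\{0\}$ is a holomorphic function $F_a(x,y)$ of $|x|,|y|,|a|<10$, real at real points, such that

$$|F_a(x,y)-(a-x^2)|\le\delta,\qquad \partial_xF_a(0,0)=0,\qquad -\partial_yF_a=\beta e^{\psi},\quad|\psi|\le1.\tag{2.1}$$

It defines the map $\mathbf F(x,y)=(F(x,y),x)$, which is injective on real points. We write orbits as sequences $x_{k+1}=F(x_k,x_{k-1})$. With $f=F(\cdot,0)$ we have $x_{k+1}=f(x_k)+O(\beta)$.

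The map $f$ has its critical point at $0$, and its Schwarzian derivative is at most $-1/10$ on $[-3,3]$. Let $q$ be its orientation preserving fixed point, let $\hat q$ be the other preimage of $q$, and put $J=[q,\hat q]$.

Numerical values below are those for $a-x^2$, and $\delta$ is so small that they hold to the accuracy used. If the first and last conditions of (2.1) hold on the polydisc of radius $20$ with a much smaller $\delta$, the middle one is obtained by translating $x$ and $y$ by a small function of $a$. In Sections 2 and 3 the constants $c,C$ are absolute.

Both theorems of the introduction will follow from this one.

**Theorem 2.1.** *There is $\beta_0>0$ such that every Hénon-like family with $0<|\beta|<\beta_0$ has a parameter $a\in[1.89,1.896]$ for which $\mathbf F$ has an absorbing Cantor set in the rectangle $[-1.93,1.93]\times[-5,5]$, with nowhere dense basin.*

Suppose that for some real $|a_0|\le3$ the critical orbit $c_k=f^k(0)$ lies in $[-3,3]$ and has period $N$. Put

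$$D_{ij}=\prod_{i\le k<j}f'(c_k),\qquad D=|D_{1N}|,\qquad S=\sum_{k=1}^N\frac{\partial_af(c_{k-1})}{D_{1k}}.$$

We call $a_0$ *tame* if, for some $M$,

$$N\le M,\qquad |D_{ij}|\ge 1/M\ \ (1\le i\le j\le N),\qquad \tfrac14\le S\le4,\qquad D\ge M^{20}.$$

Then also $|D_{1j}|\le MD$ and $|D_{ij}|\le M^2D$.

**Proposition 2.2.** *Let $a_0$ be tame, with $D$ large and $|\beta|\le D^{-20}$. There are affine coordinates $A$ for $a$ and $X$ for $x$ (the latter depending on $A$), with $|da/dA|\asymp D^{-2}$ and $|dx/dX|\asymp D^{-1}$, such that the following hold.*

1. *If $|X(x_0)|,|A|\le10^3$ and $|x_{-1}|\le9$, then $|x_k-c_k|\le D^{-1/2}$ for $0\le k\le N$, and*
$$X(x_N)=A-X(x_0)^2+O(D^{-1/2}).$$
*The same holds for orbits of $f$. On real points, $X(x_N)$ is an increasing function of $x_1$.*
2. *There is a chart $\Phi$ with $\Phi(X(x_N),X(x_0))=(x_1,x_0)$. It conjugates $\mathbf F^N$ to a Hénon-like family $G_A$. The Jacobian $\beta'$ of $G$ has the sign of $\beta^N$, and $|\beta'|\le(3|\beta|)^N$.*

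*Proof.* Put $\sigma=-2/(f''(0)D_{1N})$, $x=\sigma X$ and $a-a_0=\sigma A/(D_{1N}S)$. The deviations $v_k=x_k-c_k$ satisfy

$$v_{k+1}=f'(c_k)v_k+\partial_af(c_k)(a-a_0)+O(v_k^2+D^{-4}).$$

Suppose that $v_1=O(D^{-2})$, and divide by $D_{1,k+1}$. Induction gives $|v_k|\le CM^2|D_{1k}|D^{-2}$, because under this bound each divided error term is $O(M^6D^{-3})$. Hence

$$\frac{v_N}{D_{1N}}=v_1+(a-a_0)\sum_{k=2}^N\frac{\partial_af(c_{k-1})}{D_{1k}}+O(M^7D^{-3}).\tag{2.2}$$

Substituting $v_1=\frac12f''(0)x_0^2+\partial_af(0)(a-a_0)+O(D^{-3})$ gives the estimates in (1).

Now regard $x_1$ as a free variable. By (2.2) and Cauchy's estimate, $\partial x_N/\partial x_1=D_{1N}(1+O(D^{-1/2}))$. Since $D_{1N}/\sigma>0$, the function $X(x_N)$ increases with $x_1$. By Rouché's theorem, $x_1$ is a holomorphic function of $(X(x_N),X(x_0),A)$ on the polydisc of radius $10^3$. This defines $\Phi$.

In this chart $\mathbf F^N$ sends $(X(x_N),X(x_0))$ to $(X(x_{2N}),X(x_N))$. By (1) it is therefore given by a function $G=A-X^2+O(D^{-1/2})$. Its Jacobian is $(1+O(D^{-1/2}))\prod_{k=1}^N(-\partial_yF)(x_k,x_{k-1})$, and the logarithm of this varies by $O(ND^{-1/2})$. Finally we translate $X$ by $O(D^{-1/2})$ to obtain (2.1). ∎

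We call $G$ a *renormalization* of $F$. One renormalization will be used repeatedly.

For $a=1.8929\ldots$ the critical orbit of $a-x^2$ is $0,\ 1.893,\ -1.690,\ -0.964,\ \alpha,\ \alpha,\ldots$, where $\alpha=0.964$ is fixed. The series defining $S$ converges to $0.63$. Hence $f^4(0)-\alpha$ has a simple zero in $a$, and this zero persists in every Hénon-like family.

Let $z_0=0$, and let $z_{j+1}$ be the positive preimage of $z_j$. Then $z_1=1.376$, $z_2=0.719$ and $z_j\to\alpha$. For large $p$ there is a nearby parameter with $f^4(0)=z_{p-4}$. It is tame with $M=N=p$, because $|c_k|>0.7$ for $0<k<p$. We call the resulting renormalization *standard*. The period $p$ is a large even number, fixed in Section 4, and $\beta_0$ is chosen after $p$.

## 3 The estimates

A *tower* is a sequence of Hénon-like families, called *levels*, each a renormalization of the previous one with period $N\ge p$. A parameter of the first level determines the parameters of the others. For a level with Jacobian $\beta$ put

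$$r=|\beta|^{1/1000}.$$

We always require $r\le D^{-7}$, where $D$ belongs to the next renormalization. A prime refers to the next level. Note that $r'\le r^{52}$.

Each level will have an interval $I\subset J$, a rectangle $Q=I\times[-5,5]$, and a *critical strip* $U=\{|x|\le w+r\}$, where $|dx/dX|\le w\le1.92\,|dx/dX|$. We shall arrange the following properties.

- **(P1)** $F(x,y)\in\operatorname{int}I$ whenever $\operatorname{dist}(x,I)\le r$ and $|y|\le9$.
- **(P2)** If a real orbit starts as in (P1) and $|x_k|\ge w$ for $i\le k<j$, then $\prod_{i\le k<j}|f'(x_k)|\ge r(1+r)^{j-i}$.
- **(P3)** If $x_0\in U$ and $|x_0|\ge r^{10}$, then $X(x_N)\in I'$.

A point *enters* a level if its orbit meets the rectangle $Q$ of that level, embedded by the charts.

A level is *ordinary* if its parameter lies in $[1.89,1.896]$. We then take $I=[-1.93,1.93]$, and (P1) holds. Ordinary levels are always renormalized in the standard way.

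An arc in $Q$ is *crossing* if its $x$-projection contains $[-1,1]$. If the next level is ordinary, a crossing arc has a subarc which is mapped to a crossing arc of that level: let $X(x_0)$ run from $0$ to $1.9$.

### 3.1 Expansion outside the critical strip

**Lemma 3.1.** *Suppose that a level satisfies (P1), that $f(J)\subset J$ and $\operatorname{dist}(I,\partial J)\ge1/D$, and that the next level is ordinary. Then (P2) and (P3) hold with $w=1.92\,|dx/dX|$. Moreover $X(x_N)\in I'$ for every $x_0\in U$.*

*Proof.* The last statement and (P3) follow from Proposition 2.2. The same proposition shows that $P=\bigcup_{k<N}f^k\{|X|\le1.91\}$ is forward invariant under $f$. Let $\rho$ be the density of the hyperbolic metric on the components of $J\setminus P$. On an interval $(x-l,x+l')$ this density is $1/l+1/l'$ at $x$.

A monotone branch of $f$ on $(x-l,x+l')$ expands the hyperbolic metric at $x$ by at least $1+cll'$. To see this, compose with a Möbius map so that $\phi=|f'|^{-1/2}$ has $\phi(x)=1$ and $\phi'(x)=0$. The Schwarzian bound gives $\phi''\ge\phi/20$. So the two parts of the interval have images of length at most $l(1-cl^2)$ and $l'(1-cl'^2)$.

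Each component of $J\setminus f^{-1}P$ lies in a component of $J\setminus P$ and is mapped monotonically onto one. Hence, if $\operatorname{dist}(x_k,f^{-1}P)\ge D^{-3}$,

$$|f'(x_k)|\,\rho(x_{k+1})\ge(1+cD^{-6})\,\rho(x_k),\qquad c\le\rho(x_{k+1})\le CD^4 .$$

The error $x_{k+1}-f(x_k)=O(\beta)$ is negligible here.

Now let $x_k$ be the first point of the segment within $D^{-3}$ of $f^{-1}P$, if there is one. Then $|f'(x_k)|\ge c/D$, and $x_{k+1}$ is within $CD^{-3}$ of one of the intervals forming $P$. Since $|D_{ij}|\le M^2D$, the orbit stays within $CM^2D^{-2}$ of the subsequent intervals. It therefore reaches $|x|<w$ within $N$ steps. On this last stretch every product of consecutive derivatives is at least $1/(2M)$. Multiplying these bounds gives (P2). ∎

### 3.2 Holomorphic discs

A *disc of degree $d$ and radius $s$* centred at a real point $(x_0,x_{-1})$ is a real holomorphic map $(x,y)$ from the unit disc to $\mathbb C^2$ with three properties: it sends $0$ to that point, $|y|\le5$, and $x$ is proper of degree at most $d$ onto $\{|x-x_0|<s\}$. A *graph* is a disc of degree one. Its *core* is its real part over $|x-x_0|\le s/10$. Subdiscs always contain the centre.

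**Lemma 3.2.** *Let $L$ be large and $L^4|\beta|\le s\le L^{-3}$. Let $x_0,\dots,x_T$ be a real orbit in $[-3,3]$ with*

$$\prod_{i\le k<j}|f'(x_k)|\ge L^{-1}(1+1/L)^{j-i}\qquad(0\le i<j\le T).$$

*Then every disc of degree $d$ and radius at least $s$ centred at $(x_0,x_{-1})$ has a subdisc which $\mathbf F^T$ maps to a disc of degree $d$ and radius $s/L$. At intermediate times its $x$-coordinate stays within $s$ of the orbit.*

*Proof.* Put $s_0=s$ and $s_{k+1}=\min\{s,\ s_k|f'(x_k)|/(1+1/L)\}$. Then $s/L\le s_k\le s$. Where $|x-x_k|=s_k$ we have

$$F(x,y)-x_{k+1}=f'(x_k)(x-x_k)+O(s_k^2+\beta),$$

and the error is smaller than $s_k|f'(x_k)|-s_{k+1}$. By Rouché's theorem, $F$ takes each value within $s_{k+1}$ of $x_{k+1}$ at most $d$ times. Pass to the component of the preimage which contains the centre. It is simply connected by the maximum principle. Now repeat. ∎

**Lemma 3.3.** *Assume (P1) and (P2). Consider a disc of degree $d$ and radius $r$ centred in $Q$, whose centre first visits $U$ at time $T$. Then a subdisc is mapped to a disc of the next level, centred at $(X(x_{T+N}),X(x_T))$, of radius $r'$ and degree $2d$. If $|x_T|\ge r^{10}$, the degree is $d$. The same holds if the initial radius is $r/2$ and the centre is within $r/2$ of $Q$.*

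*Proof.* By tameness, every product of consecutive derivatives along $x_{T+1},\dots,x_{T+N-1}$ is at least $r$. If $|x_T|\ge r^{10}$, apply Lemma 3.2 up to time $T+N$ with $L=r^{-13}$ and $s=r^{39}$.

Otherwise apply it up to time $T$ with $L=r^{-1}$ and $s=r^3$, obtaining radius $r^4$. The next iterate wraps the boundary circle twice around the disc of radius $r^9$ about $x_{T+1}$. Then apply the lemma to the remaining $N-1$ steps, with $L=r^{-2}$ and $s=r^9$.

In both cases the final radius is at least $r^{52}\ge r'$, and passing to the coordinate $X$ increases it. ∎

**Lemma 3.4.** *Assume (P1) and (P2). In the core of a graph of radius $r$ centred in $Q$, almost every point visits $U$. The proportion of points whose first visit has $|x|<r^{10}$ is $O(r^6)$.*

*Proof.* Let $(\xi_k,\xi_{k-1})$ be a tangent vector along an orbit, so that $\xi_{k+1}=F_x\xi_k+F_y\xi_{k-1}$. While $|x_k|\ge w$, the slope bound $|\xi_{k-1}/\xi_k|\le r^{-5}$ is preserved, and $\xi_{k+1}/\xi_k=f'(x_k)(1+O(r^2))$. By (P2), $|\xi_k|$ grows exponentially.

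By Cauchy's estimate, the core of a graph of radius $r^4$ satisfies the slope bound. Since its images have bounded $x$-projection, it contains a point which reaches $|x|<w$ within a time depending only on the level. Hence a definite proportion of that core visits $U$.

If a point $z$ never visits $U$, Lemma 3.2 and Koebe's distortion theorem give arbitrarily small intervals around $z$ which are mapped with bounded distortion onto such cores. So $z$ is not a density point of the set of points which never visit $U$. This set is therefore null.

Now suppose that $z$ first visits $U$ at time $T$, with $|x_T|<r^{10}$. Let $V_z$ be the interval around $z$ which is mapped at time $T$ onto the core of a graph of radius $r^4$. All its points avoid $|x|<r^{10}$ before time $T$ and lie in $U$ at time $T$. So the points in question occupy a proportion $O(r^6)$ of $V_z$. A subcover of the $V_z$ of multiplicity two finishes the proof. ∎

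**Proposition 3.5.** *If all levels of an infinite tower satisfy (P1)–(P3) and $\beta_0$ is small, the set of points which enter every level has positive area.*

*Proof.* Fix a level $n_1$, and call a point *lost* if it never enters that level. For $n\le n_1$, let $e_n$ be the supremum of the proportion of lost points in the core of a graph of radius $r_n$ centred in $Q_n$. Then $e_{n_1}=0$.

Consider such a core with $n<n_1$. By Lemmas 3.3 and 3.4 and (P3), all but a proportion $O(r_n^6)$ of its points have a neighbourhood which is mapped, with bounded distortion, onto such a core at level $n+1$. A subcover of multiplicity two gives $e_n\le Ce_{n+1}+Cr_n^6$.

Hence $e_0\le\sum_nC^{n+1}r_n^6<1/2$, whatever $n_1$ is. Let $n_1\to\infty$ and apply Fubini's theorem to horizontal lines. ∎

**Proposition 3.6.** *Suppose that levels $n,\dots,n+k$ are ordinary, that $\ell\le r_n$, and that $r_{n+k}\le(\ell/32)^{2^k}$. Then every square of side $\ell$ in $Q_n$ contains a segment which is mapped to an arc of level $n+k$, lying within $r_{n+k}$ of $Q_{n+k}$, whose $x$-projection has length at least $r_{n+k}^2$.*

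*Proof.* By Lemmas 3.1 and 3.4, almost every point of the square visits the critical strips of these levels in turn. Choose such a point $z$ near the middle. By Lemma 3.3, the horizontal complex disc of radius $r_n$ about $z$ has a subdisc $\Omega$ which is mapped to a disc of degree $2^k$ and radius $r_{n+k}$.

Take the horizontal segment of length $\ell/4$ starting at $z$. If it leaves $\Omega$, its initial part has an image whose projection has length $r_{n+k}$.

Otherwise uniformize $\Omega$ by the unit disc. By Schwarz's lemma the segment becomes an interval $[0,s]$ with $s\ge\ell/4$. The normalized $x$-coordinate becomes a Blaschke product $B$ of degree $d\le2^k$ with $B(0)=0$. If $b_i$ are its zeros, then $|B(\zeta)|\ge2^{-d}\prod|\zeta-b_i|$. A monic polynomial of degree $d$ has maximum modulus at least $(s/4)^d$ on $[0,s]$. So the projection has length at least $r_{n+k}(\ell/32)^{2^k}$. ∎

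## 4 The coexistence argument

Under the standard renormalization $G$, orbits return to the critical strip through the positive preimage of $0$. Orbits which arrive through the negative preimage see a critical value which is higher by an amount of order $\beta$. When $G$ is close to $2-X^2$, this throws some of them out of the next level. We shall catch these orbits in a trap.

**Theorem 4.1.** *If $p$ is large and $\beta_0$ is small, every Hénon-like family $F$ with $0<\beta<\beta_0$ has the following property. Its standard renormalization $G$ has a tame parameter near $2$, giving a further level $F''$. For all parameters for which $F''$ is ordinary, the levels $F$ and $G$ satisfy (P1)–(P3). Moreover there is an open set $\Sigma\subset Q$, depending continuously on the parameter, such that:*

1. *no point of $\Sigma$ enters the level $G$;*
2. *the points whose orbits meet $\Sigma$ or enter the level $F''$ are dense in $Q$;*
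3. *every crossing arc of $F$ has a point whose orbit meets $\Sigma$;*
4. *every arc within $r$ of $Q$ whose $x$-projection has length at least $r^2$ has a subarc which is mapped to a crossing arc of $F''$.*

It suffices to show that every sequence of families with $\beta\downarrow0$ has a subsequence along which these conclusions hold. By Montel's theorem we may assume that $F$ and $G$ converge. In this section $o(1)$ refers to the sequence. Constants may depend on $p$ and on the limit unless they are called absolute. The Jacobian of $G$ is $O(\beta^{100})$.

### 4.1 Two critical values

From now on $J=[q,\hat q]$ refers to $g=G(\cdot,0)$, in the coordinate $X$. Let $\mu\approx4$ be the multiplier of $q$, and let $\Psi$ be the linearizing map:

$$\Psi(0)=q,\qquad\Psi'(0)=1,\qquad g(\Psi(t))=\Psi(\mu t).$$

Near $\hat q$ put $\tau=\Psi^{-1}\circ g$. This function is decreasing, and positive inside $J$. The function $t^+(A)=\tau(g(0))$ has a simple zero near $2$. All parameters used below lie within $O(\beta)$ of this zero. We denote the corresponding limit maps by $f_*$ and $g_*$, so that $g_*(0)=\hat q$.

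We use two classical results [MS, Chapters II and III]. By Singer's theorem, every non-repelling cycle of a unimodal map with negative Schwarzian derivative attracts the critical point or a boundary point. So all cycles of $f_*$ are repelling. Mañé's theorem then gives $|Df_*^k(x)|\ge c\lambda^k$, with $\lambda>1$, for orbit segments avoiding a given neighbourhood of $0$.

This estimate passes to orbits of $\mathbf F$. Hence $F$ satisfies (P2) with $w=|dx/dX|$. Moreover, while $|x_k|\ge w$, a tangent vector of bounded slope keeps a bounded slope, and

$$\xi_{k+1}/\xi_k=f'(x_k)+O(\beta),\qquad|\xi_j/\xi_i|\ge c\lambda^{j-i}.\tag{4.1}$$

After a bounded time every orbit in $Q$ stays in $[-1.75,1.9]$. A visit $x_0\in U$ of such an orbit has $x_{-1}\approx\pm1.376$. We call it *positive* or *negative* according to this sign.

For a positive visit, $x_{-1}$ differs by $O(\beta)$ from its value on the orbit which defines $g$. Therefore

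$$X(x_p)=g(X(x_0))+O(\beta^2).\tag{4.2}$$

For a negative visit $x_{-2}\approx\pm1.808$, and only the plus sign is possible. This is the reason for our choice of the standard renormalization. Define $\gamma(x_0)\approx-1.376$ by the equations $x_0=F(\gamma,y)$ and $\gamma=F(y,0)$, with $y\approx1.808$. Every negative visit then satisfies

$$x_{-1}=\gamma(x_0)+O(\beta^2).\tag{4.3}$$

Let $h(X(x_0))$ be the value of $X(x_p)$ when $x_{-1}=\gamma(x_0)$. Recall that $\partial_yF<0$ and that $X(x_p)$ increases with $x_1$. Hence $(h-g)/\beta$ is a bounded holomorphic function of $(X,A)$, which is positive and bounded away from zero at real points.

So $h$ has a critical point $X_c=O(\beta)$, and $t^-=\tau(h(X_c))$ satisfies $t^+-t^-\asymp\beta$. Passing to a subsequence, we may write

$$t^+-t^-=\mu^{-n_0}(\kappa+o(1)),\qquad\kappa\ge1,$$

with integers $n_0=O(\log(1/\beta))$ and $\kappa$ fixed. This holds throughout our parameter range, on which $\mu^{n_0}$ varies only by a factor $1+o(1)$.

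**Lemma 4.2.** *There are arbitrarily small $t_*>0$ such that the $f_*$-orbit of the point with coordinate $X=\Psi(-t_*)$ hits the negative preimage $z^-$ of $0$.*

*Proof.* Let $V$ be the union of the forward $f_*$-images of a slight enlargement of $J$ beyond $q$. The orbit of $J$ stays near the points $c_k$, so it misses $z^-$. It therefore suffices to prove that $z^-\in V$.

Suppose not, and let $V_0$ be the component of $V$ containing $J$. Then $f_*^p(V_0)\subset V_0$. Also $V_0\subset\{|x|<0.65\}$, since otherwise $f_*^2(V_0)$ contains $z^-$. For $0<k<p$ the interval $f_*^k(V_0)$ has a point with $|x|>0.65$, so it cannot contain $0$.

Thus $f_*^p$ is increasing on the part of $V_0$ beyond $q$, and maps this part into itself. As $q$ is repelling, there is a non-repelling fixed point in its closure. This contradicts Singer's theorem. ∎

Fix such a $t_*<1/2$. This orbit avoids $J$ until it reaches $0$.

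### 4.2 The trap

Fix an integer $m\ge0$, to be chosen below, and put $n=n_0+m$. Consider an orbit with $\tau(X(x_p))=t$, where $\mu^nt$ is close to $-t_*$. After $n+1$ further iterates of $G$ it has coordinate $\Psi(\mu^nt)+O(\beta^{10})$. It then follows the orbit of Lemma 4.2 and makes a negative visit to $U$, at

$$X=H(\mu^nt)+O(\beta^{10}).$$

Here $H$ is holomorphic, does not depend on $m$, and converges to a function with a simple zero at $-t_*$.

By the intermediate value theorem there is $A_1$ with $H(\mu^nt^-)=X_c$. At this parameter

$$t^+=\mu^{-n_0}(t_m+o(1)),\qquad t_m=\kappa-t_*\mu^{-m}.\tag{4.4}$$

Introduce the variables $Z,B,W$ by

$$X(x_0)-X_c=s_1\mu^{-n}Z,\qquad A-A_1=s_2\mu^{-2n}B,\qquad x_{-1}-\gamma(x_0)=\beta W.$$

The function $h$ has a non-degenerate critical point, and $\partial_At^-$ is bounded away from zero. Changing $x_{-1}$ by $\beta W$ changes $t$ by $O(\beta^2W)$. So we can choose $s_1,s_2$, bounded and bounded away from zero independently of $m$, such that the next visit has coordinate

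$$Z'=B-Z^2+O(W)+o(1),\tag{4.5}$$

uniformly on bounded sets of complex $(Z,B,W)$. By (4.3), $W=O(\beta)$ at every negative visit. Define

$$\Delta=\{|B|\le1/20\},\qquad\Sigma=\{|Z|<0.9,\ |W|<C\beta\},$$

where $C$ is twice the constant in (4.3). For $A\in\Delta$ every point of $\Sigma$ returns to $\Sigma$. Note that $|\Delta|\ge c\mu^{-2n}$, with $c$ independent of $m$.

### 4.3 Choosing the trap

We need the critical orbit of $g$ to expand $\Delta$ sufficiently before it comes back near $0$. The next lemma says that a suitable choice of $m$ achieves this.

Put $\varrho(x)=((x-q)(\hat q-x))^{-1/2}$ and $\epsilon=\hat q-g(0)$. For $\epsilon\ge0$, the derivative of $g$ at $x$ in the metric $\varrho\,|dx|$ equals

$$\vartheta\,\frac{|x|}{\sqrt{x^2+\epsilon}},\qquad1.9\le\vartheta\le2.1.\tag{4.6}$$

For $A-x^2$ this is an identity with $\vartheta=2$. The general case follows from (2.1), after factoring out the zeros of $g'$ and $g-q$.

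In the rest of this subsection $\Psi$ and $\mu$ belong to $g_*$. Let

$$\chi(\theta)=\tfrac12(q+\hat q)-\tfrac12(\hat q-q)\cos\theta .$$

Then $g_*\circ\chi=\chi\circ\hat g$, where $\hat g$ is analytic, $\hat g(0)=0$, $\hat g(\theta+2\pi)=\hat g(\theta)+4\pi$ and $1.9\le\hat g'\le2.1$. For $t>0$ write $\Psi(\mu^jt)=\chi(\theta_j(t))$, where $\theta_j$ is increasing, $\theta_j(0^+)=0$ and $\theta_{j+1}=\hat g\circ\theta_j$. Thus $\theta_j'$ is the derivative of $t\mapsto\Psi(\mu^jt)$ measured in the metric $\varrho$.

**Lemma 4.3.** *For every $\Lambda$ there are $m$ and $j$ such that $\Psi(\mu^it_m)\neq0$ for all integers $i<j$, and $\theta_j'(t_m)\ge\Lambda\mu^m$.*

*Proof.* Suppose not. Then for each $m$ there is $j(m)$ with $\Psi(\mu^{j(m)}t_m)=0$ and $\theta'_{j(m)}(t_m)<\Lambda\mu^m$.

The inverse of $\hat g$ is a contraction of a complex strip. By Koebe's theorem there is $s_0>0$ such that, for $k\ge0$, $\theta_k$ is holomorphic on the disc $|t-\kappa|\le s_0/\theta_k'(\kappa)$. On this disc $|\theta_k-\theta_k(\kappa)|\le1$, and $|\theta_k'|$ varies by a factor at most $2$.

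For large $m$ let $k_m$ be the largest integer with $\theta'_{k_m}(\kappa)\le s_0\mu^m$. Put

$$\phi_m(s)=\theta_{k_m}(\kappa-t_*\mu^{-m}s),\qquad|s|\le2,$$

and subtract a multiple of $2\pi$ so that $|\phi_m|\le10$.

Since $\theta'_{k_m}(t_{m+i})\asymp\mu^m$, we have $j(m+i)\le k_m+C(i+1)$. The map $\hat g$ sends both $\chi^{-1}(0)$ and $\pi\mathbb Z$ into $\pi\mathbb Z$. Therefore, for a fixed integer $C'$,

$$\phi_m(\mu^{-i})\in\hat g^{-C'(i+1)}(\pi\mathbb Z)\qquad(i\ge0).$$

Distinct points of the set on the right are at least $2.1^{-C'(i+1)}$ apart.

Suppose that $\phi_m-\phi_{m'}$ vanishes at $1,\mu^{-1},\dots,\mu^{-(i-1)}$. By Schwarz's lemma its modulus at $\mu^{-i}$ is at most $20\mu^{-i(i-1)/2}$. For $i\ge i_0$ this is less than the separation, so the difference vanishes at $\mu^{-i}$ too. The first $i_0$ values of $\phi_m$ range over a finite set. Hence there are $m\ne m'$ with $\phi_m=\phi_{m'}$.

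It follows that $\Psi\circ L=\Psi$ on an interval of positive numbers, for an increasing affine map $L\neq\mathrm{id}$. Replacing $L$ by its inverse if necessary, assume $L(0)\ge0$. The function $\Psi$ is analytic near $[0,\infty)$, so the identity extends to a neighbourhood of $0$.

If $L(0)=0$, this contradicts $\Psi'(0)=1$. If $L(0)>0$, then $\Psi(t)=\Psi(L(t))\in J$ for small $t<0$, which is false. ∎

Take $m$ and $j$ from the lemma, and put $n_1=n_0+j+2$. For $A\in\Delta$ let $c_k(A)$ be the critical orbit of $g$, and put $E_k=\varrho(c_k)|D_{1k}|$. By (4.4), $\epsilon\asymp\beta$, and $c_1,\dots,c_{n_1-1}$ stay a fixed distance from $0$.

Moreover $E_{n_1}=(1+o(1))E$ on $\Delta$, where $E=|\tau'(\hat q)|\,\mu^{n_0}\theta_j'(t_m)$. Thus $E\ge\Lambda\mu^n$ and $E=O(1/\epsilon)$. In particular $|\Delta|E^2\ge c\Lambda^2$, which we can make as large as we like.

### 4.4 The new renormalization

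The following growth argument uses bound periods, as in [BC].

**Lemma 4.4.** *There are absolute constants $\Lambda_0,C_1$ with the following property. If $|\Delta|E^2\ge\Lambda_0$ and $\beta$ is small, the middle half of $\Delta$ contains a tame parameter of $G$ with $\epsilon^{-40}\le D\le\epsilon^{-C_1}$.*

*Proof.* In this proof $c$, $C$ and the constants in $\asymp$ are absolute. Call the derivative of an iterate in the metric $\varrho$ its *gain*. Let $R$ be a large absolute constant. We iterate in blocks of three kinds.

- **(i)** If $|x|\ge10\sqrt\epsilon$, iterate once. By (4.6) the gain lies between $1.8$ and $2.1$.
- **(ii)** If $\epsilon^{2/3}/2\le|x|\le2/R$, iterate until the orbit has moved a small fixed distance away from $q$. By linearization the gain is $\asymp|x|/(x^2+\epsilon)$, hence at least $cR$.
- **(iii)** If $R/E\le|x|\le\epsilon^{2/3}$, iterate $n_1$ times. Since $\tau(g(x))=t^+(1+o(1))$, the orbit follows the critical orbit. The gain is $\asymp|x|E\ge R$.

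In each block the first step has gain at least $cR/(E\sqrt\epsilon)$, and every later step has gain at least $1.8$.

We have $\partial_Ac_k=D_{1k}S_k$, where $S_k$ is the $k$-th partial sum of $S$. The sum $S_{n_1}$ is close to $1-\frac14-\frac1{16}-\dots=\frac23$. Suppose that after time $n_1$ the critical orbit runs through blocks. At the start of the $i$-th block, counted from $0$, we have $E_k\ge1.8^iE/2$. Along the orbit $\varrho\le C\epsilon^{-1/2}$, so this block changes $S_k$ by at most $C\,1.8^{-i}/R$.

Hence $\frac12\le S_k\le1$ throughout. So on a parameter interval $\Delta'$ with a common sequence of blocks, $c_k$ is monotone. The $\varrho$-length of $V=c_k(\Delta')$ is comparable to $\mathcal L=\int_{\Delta'}E_k\,dA$.

Start with $k=n_1$ and with $\Delta'$ the middle half of $\Delta$. Then $\mathcal L\ge\Lambda_0/(3E)$. Continue as follows.

- If $V$ misses $(-10\sqrt\epsilon,10\sqrt\epsilon)$, apply a block (i).
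- If $V$ meets this interval and $|V|\le1/R$, shrink $\Delta'$ so that $V$ is replaced by its quarter farthest from $0$. On this quarter $|x|$ varies by a factor at most $2$, and $|x|\ge|V|/4\ge R/E$ if $\Lambda_0$ is large. Apply a block (ii) or (iii) of common length.

Each time $\mathcal L$ grows by a factor at least $1.8$, and $\max E_k$ grows by at most $C$ times that factor. Since $\mathcal L$ is bounded, the process stops after at most $C\log E$ blocks. At that moment $E_k\le E^C$, and $V$ comes within $10\sqrt\epsilon$ of $0$ and is longer than $1/R$.

So $V$ contains one of two fixed intervals. Each of them has in its interior a $g_*$-preimage of the interior fixed point of $g_*$, and the orbit of this preimage avoids $0$. After shrinking $\Delta'$ and applying boundedly many blocks (i), $V$ covers a fixed neighbourhood of the fixed point. This neighbourhood contains the $i$-th successive positive preimage of $0$, for all large $i$. Choose $A$ so that $c_k(A)$ is this preimage.

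The critical point is then periodic, and $D$ grows geometrically with $i$. We can therefore choose $i$ so that $\epsilon^{-40}\le D\le\epsilon^{-C_1}$. The period is $O(\log^2\epsilon)$. Every segment of the orbit has gain at least a fixed multiple of $\sqrt\epsilon$, so all the products $D_{ij}$ have modulus at least $\epsilon^2$. Thus the parameter is tame with $M=\epsilon^{-2}$. ∎

We now fix $p\ge10^4C_1$. The Jacobian of $G$ is at most $(3\beta)^p$, so the level $G$ satisfies the requirement $r\le D^{-7}$. Proposition 2.2 defines $F''$, and all parameters for which $F''$ is ordinary lie in $\Delta$.

### 4.5 The proof of Theorem 4.1

Take $I'=[q+\epsilon/2,\ \hat q-\epsilon/2]$. Then $G$ satisfies (P1), and Lemma 3.1 gives (P2) and (P3) for $G$.

For $F$ only (P3) remains. For any $x_{-1}$ we have $X(x_p)=g(X(x_0))+O(\beta)$, and the origin of $X$ is within $O(\beta)$ of $x=0$. Property (P3) follows because $r^{20}\gg\beta$.

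**(1)** Points of $\Sigma$ make infinitely many negative visits. A point which enters the level $G$ makes only positive visits from then on.

**(2)** By Lemmas 3.1 and 3.4, almost every point of the level $G$ enters $F''$. So it suffices to exclude a connected open set none of whose orbits meets $\Sigma$ or enters the level $G$.

By (4.2), such orbits eventually make no positive visits. At their negative visits $X=O(\sqrt\beta)$, since otherwise $X(x_p)\in I'$. In particular they never meet $\partial U$ after a bounded time. By connectedness they then all have the same visiting times.

If there are only finitely many visits, (4.1) shows that a horizontal segment acquires an unbounded projection. This is impossible.

Otherwise take a horizontal segment three steps before a visit, and follow its tangent vector. If the slopes are bounded just before a visit, the slope at the visit is $\gamma'(x_0)+O(\beta)$. Hence

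$$\frac{dX(x_p)}{dX(x_0)}=h'(X(x_0))+O(\beta^2).$$

The visit is not in $\Sigma$, so $|Z|\ge0.9$, and this derivative has modulus at least $c|X(x_0)-X_c|\ge c'\beta$.

Since $\tau(X(x_p))=O(\beta)$, the next $n_0-O(1)$ iterates of $G$ stay near $q$. They multiply the derivative by a factor $\asymp1/\beta$ and restore a bounded slope. From then until the next visit, (4.1) applies. So from one visit to the next the vector is multiplied by at least $c|X(x_0)-X_c|/\beta$. This exceeds $2$ when $|Z|$ exceeds a fixed constant.

For the remaining values of $Z$ we use (4.5). Along the curve $W=O(\beta)$ and $dW/dZ=O(\beta)$. Cauchy's estimate gives $|dZ'/dZ|=2|Z|+o(1)>1.5$.

So at successive visits the derivative of the $x$-coordinate along the segment never vanishes, and it tends uniformly to infinity. This is again impossible.

**(3)** Take a subarc on which $x_0$ runs through $[0.2,0.4]$. On it $x_1>1.7$ and $x_2<-1$, while $x_3$ runs through a fixed neighbourhood of $0$. So some point makes a negative visit with $Z=0$ at time $3$, and this visit satisfies (4.3).

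**(4)** By Mañé's estimate, the projections of the images of the arc grow until one of them meets $|x|<w$. At that time the projection has length at least $cr^2$. Choose a subarc in $U\cap\{|x|\ge c'r^2\}$ whose projection has length $c'r^2$. It enters the level $G$ with a projection of length at least $cr^4$.

At this level the two-dimensional errors are $O(\beta^{100})$. By (4.6) the $\varrho$-length of the projection grows until it meets $(-10\sqrt\epsilon,10\sqrt\epsilon)$. Two iterates later it contains $[q+C\epsilon,\ q+cr^8]$.

Since $r^8/\epsilon\to\infty$, this interval contains a pullback of $[-1.1,1.1]$ along the increasing branch of $g$. So a subarc is mapped to a crossing arc of $G$, and a smaller one to a crossing arc of $F''$. ∎

## 5 Proof of the Main Theorem

*Proof of Theorem 2.1.* Let $O_1,O_2,\dots$ be a basis of non-empty open subsets of $\operatorname{int}Q_0$. We build a tower in stages.

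At the start of stage $j$ we have levels $0,\dots,n$ and finitely many traps $\Sigma$. We consider the compact interval of parameters for which level $n$ is ordinary. For each of these parameters, the points which enter level $n$ or fall into a trap are dense in $Q_0$.

So, for each such parameter, either a point of $O_j$ falls into a trap, or an image of $O_j$ contains a square in $Q_n$. Both alternatives are open conditions on the parameter. By compactness the side $\ell\le r_n$ of the square can be chosen independently of the parameter.

Perform $k\ge1$ standard renormalizations, with $k$ so large that $r_{n+k}\le(\ell/32)^{2^k}$. This is possible because $r_{n+k}\le r_n^{52^k}$. The Jacobian is now positive, since $p$ is even. Apply Theorem 4.1 to level $n+k$. This adds two levels and one trap. The density property is preserved, by Lemmas 3.1 and 3.4 and Theorem 4.1(2).

The nested parameter intervals have a common point. For this parameter all levels satisfy (P1)–(P3). Let $K_n$ be the union of the images of the embedded rectangle $Q_n$ over one period, and put $K=\bigcap_nK_n$.

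By Proposition 2.2 the sets $K_n$ are nested. In each renormalization the piece near $x=0$ is disjoint from the others, so by injectivity all the pieces are disjoint. Each map $\mathbf F^i\circ\Phi$ with $0\le i<N$ sends the bidisc of radius $10$ into that of radius $3$. It therefore contracts the Kobayashi metric by a fixed factor, and the diameters of the pieces tend to zero.

Hence $K$ is a Cantor set on which $\mathbf F$ acts as an adding machine, and so $K$ is minimal. It has zero area because $\mathbf F(K)=K$ and $\mathbf F$ contracts area. A point belongs to $B(K)$ exactly when it enters every level. By Proposition 3.5, $B(K)$ has positive area.

It remains to see that each $O_j$ has a point which falls into a trap. Suppose that this did not happen before stage $j$. By Proposition 3.6 and Theorem 4.1(4), $O_j$ contains an arc which is mapped to a crossing arc of the last level of stage $j$. Crossing arcs pass from one ordinary level to the next. By Theorem 4.1(3), a point of $O_j$ falls into the trap of stage $j+1$.

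The traps are open and disjoint from $B(K)$. So $B(K)$ is nowhere dense in $Q_0$. Every point of $B(K)$ has an iterate in the interior of $Q_0$, so the whole basin is nowhere dense. ∎

Theorem 1.1 is the case $F=a-x^2-by$. For the Main Theorem we need a holomorphic version of the classical rescaling near a tangency [PT, Chapter 3].

**Lemma 5.1.** *Under the hypotheses of the Main Theorem, there are Hénon-like families with arbitrarily small Jacobian which are conjugate to restrictions of iterates of $\varphi_t$, for $t$ in intervals tending to $0$.*

*Proof.* Passing to an iterate, assume that the saddle is fixed, with eigenvalues $0<\lambda_s<1<\lambda_u$. Straighten its invariant manifolds and linearize the map along them. In the resulting holomorphic coordinates

$$\varphi_t(u,s)=\big(\lambda_uu(1+sP_1),\ \lambda_ss(1+uP_2)\big).$$

After scaling, $P_1$ and $P_2$ are small on $|u|,|s|\le2$.

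Given $|u_n|,|s_0|\le1$, an orbit segment with these boundary values is a solution of

$$u_k=\lambda_u^{k-n}u_n\prod_{k\le i<n}(1+s_iP_1)^{-1},\qquad s_k=\lambda_s^ks_0\prod_{i<k}(1+u_iP_2).$$

The right-hand sides map the polydisc $|u_k|<2|\lambda_u|^{k-n}$, $|s_k|<2|\lambda_s|^k$ compactly into itself. So there is a unique solution, holomorphic in the data. Thus

$$u_0=\lambda_u^{-n}\mathcal U_n(u_n,s_0,t),\qquad s_n=\lambda_s^n\mathcal S_n(u_n,s_0,t),$$

where $\mathcal U_n-u_n$ and $\mathcal S_n-s_0$ are uniformly small.

A fixed iterate of $\varphi_t$ maps a neighbourhood of a point $(u^*,0)$ to a neighbourhood of a point $(0,s^*)$, with $|u^*|,|s^*|<1/2$. Write it as $(u^*+x,s)\mapsto(T_1,T_2)$. We may choose $u^*=u^*(t)$ so that

$$T_1(x,0,t)=\nu(t)-\kappa_0(t)x^2+O(x^3),\qquad\nu(0)=0,\quad\nu'(0)\kappa_0(0)\ne0 .$$

At the origin, $\partial_sT_1\ne0$ and $\partial_xT_2\neq0$.

Two successive passages $(u^*+x,s)$ and $(u^*+x',s')$, with $n$ steps near the saddle between them, are related by

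$$T_1(x,s,t)=\lambda_u^{-n}\mathcal U_n(u^*+x',T_2,t),\qquad s'=\lambda_s^n\mathcal S_n(u^*+x',T_2,t).$$

The first equation determines $s$ from $(x',x,t)$ on a fixed small polydisc, so $(x',x)$ is a chart. The second shows that $\lambda_s^{-n}s'$ is bounded, and that $\lambda_s^{-n}\partial s'/\partial x$ is bounded and bounded away from zero.

The next coordinate $x''$ is determined by the first equation for the following passage. Choose a real $t_n=O(\lambda_u^{-n})$ for which $x=x'=x''=0$ is a solution. Let $x,x',x''=O(\lambda_u^{-n})$ and $t-t_n=O(\lambda_u^{-2n})$. Since $\lambda_s\lambda_u<1$, the variation of $s'$ is $o(\lambda_u^{-2n})$. The equation becomes

$$\nu'(0)(t-t_n)-\kappa_0(0)x'^2=\lambda_u^{-n}(l_nx''+l_n'x')+o(\lambda_u^{-2n}),$$

with $l_n$ close to $1$ and $l'_n$ bounded. Affine changes of coordinate and parameter turn this into $X''=A-X'^2+o(1)$ on the polydisc of radius $20$.

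Finally, $\partial x''/\partial x$ is $(\lambda_s\lambda_u)^n$ times a product of factors which are bounded and bounded away from zero. Each factor varies by $o(1)$ on this shrinking domain. So (2.1) holds after a small translation. ∎

*Proof of the Main Theorem.* Apply Theorem 2.1 to a family given by Lemma 5.1. We obtain an absorbing Cantor set $K$ for an iterate of $\varphi_t$, contained in the interior of a trapping rectangle.

The union of the $\varphi_t$-images of $K$ is a minimal Cantor set of zero area. Its basin contains $B(K)$, so it has positive area. Every point of this basin has a neighbourhood which some iterate maps diffeomorphically into the rectangle, carrying points of the basin to points of $B(K)$. Hence the basin is nowhere dense. ∎
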